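\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{que}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\out}{\operatorname{Out}}
\newcommand{\isom}{\operatorname{Isom}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cH}{\mathcal H}
\newcommand{\N}{\mathbb N}

\begin{document}

\title[Right-angled buildings of infinite thickness]{Quasi-isometric classification of right-angled buildings of infinite thickness: the case of one-dimensional boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A right-angled Artin group with its syllable metric is a right-angled building of infinite thickness. The isometry type of this building determines the defining graph. We show that its quasi-isometry type can forget almost everything: the hyperbolic ones whose Weyl groups have connected one-dimensional boundary are all quasi-isometric to each other. In particular, graphs of girth at least five give exactly four quasi-isometry classes, and the rigidity theorem of Bourdon and Pajot fails in infinite thickness. The proof rests on a quasisymmetric uniformization theorem for infinitely branching curves.
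\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\subsection{Background and Summary of Results}
Let $\Gamma$ be a finite simplicial graph, and let $G(\Gamma)$ and $W(\Gamma)$ be the associated right-angled Artin and Coxeter groups. In the \emph{syllable metric} on $G(\Gamma)$, every nontrivial power of a standard generator has length one. The corresponding Cayley graph $\Delta(\Gamma)$ is the chamber graph of a right-angled building with Weyl group $W(\Gamma)$, in which each panel has countably infinitely many chambers.

The rigidity theory of right-angled Artin groups runs through this building. Bestvina, Kleiner and Sageev \cite{BKS08} treated \emph{atomic} graphs, that is, connected graphs of girth at least five and minimal valence at least two without separating closed stars. Huang \cite{Hua17} treated all graphs with $\out(G(\Gamma))$ finite. In both papers a quasi-isometry for the word metric is straightened to an isomorphism of buildings, and the building determines the graph. Huang also identified the isometry group of $\Delta(\Gamma)$ with the automorphism group of the extension graph when $\out(G(\Gamma))$ is finite and $G(\Gamma)$ is not cyclic \cite[Section 4.3]{Hua17}. The description of all groups quasi-isometric to such a group in \cite{HK18} starts from their action on the building.

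It is natural to ask whether this rigidity is already present in the large scale geometry of $\Delta(\Gamma)$. Two analogies suggest that it is.
\begin{enumerate}
\item \emph{Buildings.} Thick irreducible Euclidean buildings of higher rank are quasi-isometrically rigid \cite{KL97}. So are thick locally finite Fuchsian buildings, by Bourdon and Pajot \cite{BP00} in the right-angled case and by Xie \cite{Xie06} in general.
\item \emph{Mapping class groups.} In the dictionary of Kim and Koberda \cite{KK14}, the syllable metric corresponds to the Weil--Petersson metric. The latter is quasi-isometrically rigid for all but finitely many surfaces \cite{Bow20}.
\end{enumerate}
We prove that for atomic graphs, and for many others, the opposite is true. Let $C_5$ be the pentagon. Recall that $W(\Gamma)$ is hyperbolic if and only if $\Gamma$ has no induced $4$-cycle.

\begin{thm}\label{main}
The building $\Delta(\Gamma)$ is quasi-isometric to $\Delta(C_5)$ if and only if $W(\Gamma)$ is hyperbolic and its boundary is connected and one-dimensional.
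\end{thm}

The condition holds for every atomic graph. For example, the pentagon, the Petersen graph and the incidence graphs of all finite projective planes give quasi-isometric buildings. Non-isomorphic atomic graphs have non-isomorphic extension graphs \cite{Hua17}, so these quasi-isometries cannot respect the pattern of walls.

Theorem \ref{main} leads to a complete classification when the boundary has dimension at most one. This includes all graphs of girth at least five. The empty set counts as a clique.

\begin{thm}\label{four}
Suppose $W(\Gamma)$ is hyperbolic and $\dim\partial W(\Gamma)\le1$. Then $\Delta(\Gamma)$ is quasi-isometric to exactly one of the following:
\begin{enumerate}
\item a point, if $\Gamma$ is complete;
\item the regular tree of countably infinite valence, if $\Gamma$ is chordal and not complete;
\item $\Delta(C_5)$, if $\Gamma$ is not complete and has no separating clique;
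\item $\Delta(C_5\sqcup C_5)$, in all remaining cases.
\end{enumerate}
\end{thm}

The building $\Delta(C_5)$ is Bourdon's building \cite{Bou97} with the thickness made infinite. The next result says that local finiteness cannot be dropped from the theorem of Bourdon and Pajot.

\begin{thm}\label{nonrigid}
Let $\Gamma$ be as in Theorem \ref{main}. Then $\Delta(\Gamma)$ has a quasi-isometry which is not at bounded distance from any isometry.
\end{thm}

The group $\isom(\Delta(\Gamma))$ is Polish in the topology of pointwise convergence, so it can be studied in Rosendal's coarse geometry of topological groups \cite{Ros22}.

\begin{cor}\label{polish}
The Polish groups $\isom(\Delta(\Gamma))$, with $\Gamma$ as in Theorem \ref{main}, are all quasi-isometric. In particular this applies to the automorphism groups of the extension graphs of atomic graphs.
\end{cor}

These results come from a theorem about metric spaces. In Definition \ref{curve} we introduce \emph{uniformly branching curves}. Roughly, these are complete spaces which, uniformly at all scales and locations, are connected, are one-dimensional, and contain infinitely many well separated small perturbations of any subset.

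\begin{thm}\label{unif}
Any two uniformly branching curves are power quasisymmetric.
\end{thm}

Theorem \ref{unif} belongs with the uniformization theorems for the circle \cite{TV80} and the Cantor set \cite{DS97}. It can be read as a quantitative counterpart of the topological characterization of the N\"obeling curve \cite{KLT97}. For Menger curves there is no such statement. The boundaries of Bourdon's locally finite buildings are all Menger curves \cite{DO07}, but they have infinitely many different conformal dimensions \cite{Bou97}.

Two limitations should be stated. We obtain no new case of the classification of right-angled Artin groups in the word metric. Our method is also confined to one-dimensional boundaries.

\begin{que}
Suppose $W(\Gamma)$ and $W(\Gamma')$ are hyperbolic and their boundaries are spheres of the same dimension $n\ge2$. Are $\Delta(\Gamma)$ and $\Delta(\Gamma')$ quasi-isometric?
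\end{que}

\subsection{Comments on the Proof}
To compare two curves $Z$ and $Z'$, we cover them by connected sets with the same nerve and refine the two covers alternately. This back and forth scheme comes from the topological theory of Menger and N\"obeling spaces \cite{And58,Bes88,Nag13}. To obtain a quasisymmetry one must keep the shapes of the sets bounded for infinitely many steps.

We measure the shape of a set by its \emph{width}. This is its intrinsic diameter, in units of the distance between sets that do not meet. One can cut the sets in $Z'$ so as to divide their width by about $R$. Copying this subdivision to $Z$ requires about $R$ thin layers inside each set, and at first sight this multiplies the width in $Z$ by at least $R$. With a further constant lost in each step, the shapes would degenerate.

The main point is Proposition \ref{key}. It copies the subdivision at the cost
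\[
D\longmapsto C_1D+\Phi(R),\qquad\text{where $C_1$ does not depend on $R$.}
\]
Each of the new sets is given its own thick tube running through the old set. Infinite branching leaves room for all these tubes at a thickness independent of their number. We let the unit of length vary from point to point, so that it is large on the tubes and small on the thin layers. A point then reaches its tube at a cost $\Phi(R)$ and travels along it at a cost $C_1D$. For large $R$ a full round of the back and forth is a contraction on widths.

\subsection{Organization of the Paper}
Section \ref{prelim} recalls facts about boundaries and sets up coordinates on $\Delta(\Gamma)$. In Section \ref{curves} we define uniformly branching curves and show that the boundaries of our buildings are examples. Section \ref{charts} shows that every subdivision of bounded complexity can be realized. Theorem \ref{unif} is proved in Section \ref{limit}, and the results on buildings in Section \ref{buildings}.

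\section{Preliminaries}\label{prelim}
\subsection{Notation and Conventions}
Graphs are simplicial and countable. Two vertices are \emph{close} if they are equal or adjacent. Balls are closed. We write $a\asymp b$ if the ratio $a/b$ is bounded above and below by positive constants. The letter $C$ denotes a constant that may change from line to line. A cover is \emph{two-colored with gap $r$} if its members are divided into two colors so that distinct members of one color are at distance at least $r$.

\subsection{Boundaries of hyperbolic spaces}
A homeomorphism $f$ of metric spaces is a \emph{power quasisymmetry} if there are $C,\beta\ge1$ such that for all distinct $x,y,z$,
\[
\frac{d(fx,fy)}{d(fx,fz)}\le C\max\{\tau^{\beta},\tau^{1/\beta}\},\qquad \tau=\frac{d(x,y)}{d(x,z)}.
\]
The boundary of a hyperbolic space carries \emph{visual metrics} $d(x,y)\asymp e^{-\epsilon(x|y)}$ for all small $\epsilon>0$. We call a geodesic space \emph{visual} if every point is within a uniformly bounded distance of a geodesic ray from the base point.

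\begin{thm}[{\cite[Sections 6--8]{BS00}}]\label{BS}
Let $X,X'$ be visual geodesic hyperbolic spaces, not necessarily proper. Their boundaries are bounded and complete. Every quasi-isometry $X\to X'$ induces a power quasisymmetry $\partial X\to\partial X'$, and every power quasisymmetry arises in this way.
\end{thm}

\begin{thm}\label{base}
Let $W$ be a one-ended hyperbolic group, and give $\partial W$ a visual metric. There is a constant $C$ such that:
\begin{enumerate}
\item every ball is covered by $C$ balls of half the radius \cite{BS00};
\item any two points $x,y$ lie in a connected set of diameter at most $Cd(x,y)$ \cite{BK05};
\item if $\dim\partial W=1$, then for each $r\in(0,1]$ there is a cover by sets of diameter at most $r$ which is two-colored with gap $r/C$ \cite{BL08}.
\end{enumerate}
\end{thm}

The group $W(\Gamma)$ is one-ended if and only if $\Gamma$ is not complete and has no separating clique \cite[Section 8.7]{Dav08}. If $\Gamma$ has girth at least five, then the Davis complex has dimension at most two, so $\dim\partial W(\Gamma)\le1$ by \cite{BM91}.

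\subsection{Coordinates on the building}\label{coords}
Write $W=W(\Gamma)$ and $\Delta=\Delta(\Gamma)$. For $w\in W$, let $\cH(w)$ be the set of walls separating $1$ from $w$. Put $M'<M$ if $M'$ separates $1$ from $M$. The prefixes of $w$ correspond to the initial subsets of the poset $\cH(w)$. The smallest prefix containing a wall $M$ depends only on $M$, and we denote its length by $|M|$.

Identify the set of nonzero exponents with $\N$. By the normal form for graph products \cite{Gre90}, a vertex of $\Delta$ is a pair $g=(w,a)$, where $w\in W$ and $a\colon\cH(w)\to\N$ records the exponents of the syllables. We call $a(M)$ the \emph{label} of $M$. The distance from $1$ to $g$ is $|g|=|w|$. An edge of $\Delta$ adds a maximal wall, removes one, or changes the label of one. A prefix of $g$ is a prefix of $w$ with the restricted labels.

Two vertices $g,g'$ have a largest common prefix $g\wedge g'$. After it is cancelled in $g^{-1}g'$, only pairwise commuting initial syllables can merge. Hence
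\begin{equation}\label{product}
|g\wedge g'|\le(g|g')\le|g\wedge g'|+|\Gamma|.
\end{equation}
Each function $a$ from the set of all walls to $\N$ defines an isometric embedding $\sigma_a\colon W\to\Delta$ by $w\mapsto(w,a|_{\cH(w)})$. It is a section of the projection $\pi(w,a)=w$.

Now assume that $W$ is infinite and $\delta$-hyperbolic. Two prefixes $c,c'$ of one element satisfy $|c\wedge c'|\ge\min\{|c|,|c'|\}-\delta$. Applying this to $g\wedge g'$ and $g'\wedge g''$, we see from \eqref{product} that $\Delta$ is hyperbolic. It is visual, because $W$ is visual and the sections cover $\Delta$. Give $\partial W$ and $\partial\Delta$ visual metrics of diameter at most one with the same parameter $\epsilon$. Then $\pi$ induces a Lipschitz map of boundaries, and the $\sigma_a$ induce uniformly bi-Lipschitz sections of it.

A \emph{ray} will mean a geodesic ray $\xi$ in $W$ starting at $1$, and $\cH(\xi)$ is the set of walls it crosses. A labeled ray $(\xi,a)$ determines a point $[\xi,a]\in\partial\Delta$. By \eqref{product}, the distance between two such points is $\asymp e^{-\epsilon n}$, where $n\le\infty$ is the supremum of the lengths of common prefixes.

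\begin{lem}
Every point of $\partial\Delta$ has the form $[\xi,a]$.
\end{lem}

\begin{proof}
Let $g_m$ converge to the point. Given $k$, there is $n$ with $|g_n\wedge g_m|\ge k$ for all $m\ge n$, and $g_n$ has finitely many prefixes. So after passing to a subsequence, for each $k$ some $c_k$ of length $k$ is a prefix of almost all $g_m$. The labels of the $c_k$ are compatible. Geodesics from $1$ to $\pi(c_k)$ subconverge to a ray $\xi$. With these labels, each finite prefix of $\xi$ is a prefix of almost all $g_m$.
\end{proof}

\section{Uniformly branching curves}\label{curves}
\subsection{Gauges and widths}
Let $Z$ be a metric space and fix $\alpha\in(0,1]$. For $r>0$, an \emph{$r$-arc} is a path $\gamma\colon[0,1]\to Z$, not necessarily injective, with
\[
d(\gamma(a),\gamma(b))\le r|a-b|^{\alpha}.
\]
A \emph{gauge} is a $\frac12$-Lipschitz function $s\colon Z\to(0,1]$. It serves as a variable unit of length. An \emph{$s$-arc} is a path that is an $r$-arc for $r$ equal to the minimum of $s$ along it. The \emph{$s$-width} of a nonempty set $U$ is the least $n\ge1$ such that any two points of $U$ are joined inside $U$ by a concatenation of $n$ $s$-arcs.

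The \emph{$s$-ball} $B_s(x)$ is the ball of radius $s(x)$ about $x$, and $N_s(U)=\bigcup_{x\in U}B_s(x)$. Two sets are \emph{$s$-separated} if no $s$-ball meets both.

\begin{definition}\label{curve}
A complete metric space $Z$ with $0<\diam Z\le1$ is a \emph{uniformly branching curve} if there are $\alpha\in(0,1]$ and $L\ge10$ such that the following hold.
\begin{enumerate}
\item[(Z1)] Any two distinct points $x,y$ are joined by an $Ld(x,y)$-arc.
\item[(Z2)] For each $r\in(0,1]$ there is a countable cover by sets of $r$-width at most $L$ which is two-colored with gap $r/L$.
\item[(Z3)] There are $L$-Lipschitz maps $h_{s,i}\colon Z\to Z$, one for each gauge $s$ and each $i\in\N$, such that $d(x,h_{s,i}(x))\le s(x)$ and
\[
d(h_{s,i}(x),h_{t,j}(y))\ge\tfrac1L\min\{s(x),t(y)\}\qquad\text{whenever }i\ne j.
\]
\end{enumerate}
\end{definition}

For a gauge $t$, the \emph{thickening} $U^{+t}$ is the union of all $Lt(x)$-arcs starting at points $x\in U$. We write $t\ll s$ to mean that $t=\lambda s$ for a sufficiently small constant $\lambda$, which may depend on $L$, $\alpha$ and constants already fixed, but not on $s$. The following facts will be used without further comment.
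\begin{itemize}
\item If $s'\ge\lambda s$ on $U$, then the $s'$-width of $U$ is at most $\lceil\lambda^{-1/\alpha}\rceil$ times its $s$-width. This follows by subdividing arcs.
\item By (Z1), $N_t(U)\subset U^{+t}\subset N_{Lt}(U)$. If $t\ll s$, thickening increases the $s$-width by at most two.
\item If $t\ll s$, then $h_{t,i}$ multiplies $s$-widths by at most a constant. If moreover $t'\le t$ is a constant multiple of $t$ and $i\neq j$, then the images of $h_{t,i}$ and $h_{t',j}$ are $t'/(8L)$-separated.
\end{itemize}

\subsection{The boundary of the building}
\begin{prop}\label{isCurve}
Suppose $W(\Gamma)$ is hyperbolic with connected one-dimensional boundary. Then $\partial\Delta(\Gamma)$ is a uniformly branching curve.
\end{prop}

A vertex of $\Gamma$ adjacent to all others contributes a bounded direct factor to $\Delta$ and to $W$. So we assume that there is no such vertex. We need two lemmas.

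\begin{lem}\label{walls}
There is a constant $K$ such that the following hold for every $c\in W$.
\begin{enumerate}
\item There is a family of at most $K$ rays, whose endpoints $z$ satisfy $(z|c)\ge|c|-K$, such that every wall crossed by all of them belongs to $\cH(c)$.
\item If $c\ne1$, then some $M\in\cH(c)$ has $|M|\ge|c|-K$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Call a boundary point \emph{interior} to a halfspace if it is not a limit point of the opposite halfspace. This is an open condition. For a generator $v$, choose a generator $u$ that does not commute with it. The two ends of the axis of $uv$ are interior to the two halfspaces of $v$. As $\partial W$ has no isolated points, we can choose two distinct points interior to the halfspace of $v$ that contains $1$. Let $E$ be the finite set of all these points.

Let $M\notin\cH(c)$. The halfspace of $M$ containing $c$ also contains $1$, and it contains a halfspace which contains $c$ and is bounded by a wall adjacent to $c$. So two points of $cE$ are interior to it, and rays to these points do not cross $M$. Their Gromov product based at $c$ is uniformly bounded. By hyperbolicity one of them, say $z$, has $(1|z)_c\le K$, which gives $(z|c)\ge|c|-K$ after enlarging $K$. It suffices to take one ray to each such point of $cE$.

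(2) Let geodesic triangles in $W$ be $\delta$-slim, and let $k$ bound the number of walls whose carriers come within $\delta$ of a given vertex. We may assume $|c|>k$. Take $p$ on a geodesic from $1$ to $c$ with $d(p,c)=k+1$. Some wall $M$ crossed after $p$ has its carrier more than $\delta$ from $p$. Let $M'$ be crossed before $p$. If $M'$ crosses $M$, then convexity of carriers and slimness show that the carrier of $M'$ is within $\delta$ of $p$. Otherwise $M'<M$. Thus $|M|\ge|c|-2k-1$.
\end{proof}

\begin{lem}\label{lift}
Let $\xi_0,\dots,\xi_m$ be rays, and let $\gamma_i$ be a path in $\partial W$ from the endpoint of $\xi_i$ to that of $\xi_{i+1}$. Suppose the labelings $a$ and $a'$ agree on $\cH=\bigcap_i\cH(\xi_i)$. Then $[\xi_0,a]$ and $[\xi_m,a']$ are joined by a concatenation of paths $\sigma_{a_i}\circ\gamma_i$, where each $a_i$ agrees with $a$ on $\cH$.
\end{lem}

\begin{proof}
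Extend $a'$ to all walls. Let $a_i$ equal $a$ on $\cH(\xi_0)\cap\dots\cap\cH(\xi_i)$ and $a'$ elsewhere. Then $a_0=a$ on $\cH(\xi_0)$, $a_{i-1}=a_i$ on $\cH(\xi_i)$, and $a_m=a'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{isCurve}]
\emph{Step 1: (Z1).} By Theorem \ref{base} (1) and (2), there is $n\ge2$ such that any $z,z'\in\partial W$ are joined by a chain of $n$ steps of length at most $d(z,z')/2$. Iterating this subdivision produces a $Cd(z,z')$-arc with $\alpha=\log2/\log n$. So $\partial W$ satisfies (Z1).

Let $x=[\xi,a]$ and $y=[\xi',a']$ be distinct, with largest common prefix $c$. Insert the rays given by Lemma \ref{walls} (1) for $\pi(c)$ between $\xi$ and $\xi'$. All their endpoints are within $Cd(x,y)$ of each other. Join consecutive endpoints by $Cd(x,y)$-arcs and apply Lemma \ref{lift}. The result is a concatenation of boundedly many $Cd(x,y)$-arcs, hence is such an arc with a larger $C$.

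\emph{Step 2: (Z2).} We first improve the cover of Theorem \ref{base} (3). Fix a small constant $\theta$. Replace each member by the union of the sets $\{p\}^{+\theta r}$, where $p$ runs over a $\theta r$-net in it. The net has bounded cardinality. As long as two path components of this union are within $\theta'r$ of each other, join them by an arc from (Z1). This happens boundedly many times, so for small $\theta'$ different members of one color stay far apart. The resulting path components $V$ have bounded $r$-width and diameter $\asymp r$. They form a cover of $\partial W$ which is two-colored with gap $r/C$.

Put $V^0=V$ and $V^{j+1}=(V^j)^{+\theta''r}$. Let $\cH(V^j)$ be the set of walls crossed by all rays ending in $V^j$. These sets decrease with $j$. Define $\ell$ by $e^{-\epsilon\ell}=r$. Two rays ending far apart in $V$ have at most $\ell+C$ walls in common. On the other hand, as long as $V^j\subset N_r(V)$, all rays ending in $V^j$ pass uniformly near one vertex $c$ with $|c|\ge\ell-C$. They all cross each wall of $\cH(c)$ that does not pass near $c$, so $|\cH(V^j)|\ge\ell-C$. These constants do not depend on $\theta''$. Hence for small $\theta''$ there is a bounded index $j$ with
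\[
\cH(V^j)=\cH(V^{j+1})=:\cH,
\]
and the sets $V^j$ chosen for the various $V$ still have gap $r/C$.

For $b\colon\cH\to\N$, let $V_b$ be the set of all $[\xi,a]$ such that $\xi$ ends in $V^j$ and $a|_{\cH}=b$. Give it the color of $V$. These countably many sets cover $\partial\Delta$. By the two estimates above, $\cH$ is the set of walls common to a bounded number of rays ending in $V^j$. So $V_b$ has bounded $r$-width by Lemma \ref{lift}.

Sets of one color lying over different $V$ are far apart, since $\pi$ is Lipschitz. Now let $x\in V_b$ and $y\in V_{b'}$ with $b(M)\neq b'(M)$, and let $c$ be a common prefix of their labeled rays. Then $c$ does not contain $M$. By Lemma \ref{walls} (1), some ray that does not cross $M$ ends within $Ce^{-\epsilon|c|}$ of $\pi(x)$. Its endpoint is not in $V^{j+1}$, so $Ce^{-\epsilon|c|}\ge\theta''r$. Thus $d(x,y)\ge r/C$.

\emph{Step 3: (Z3).} Fix a large constant $C_0$. Call a vertex $c$ of $\Delta$ \emph{$s$-small} if it is a prefix of a labeled ray whose endpoint $x$ satisfies $s(x)\ge C_0e^{-\epsilon|c|}$. Since $s$ is Lipschitz, the endpoint $y$ of any labeled ray with prefix $c$ then satisfies
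\begin{equation}\label{small}
s(y)\ge\tfrac12C_0e^{-\epsilon|c|}.
\end{equation}
Given a labeled ray, change the label of a wall $M$ to $i$ whenever the smallest prefix containing $M$, with its original labels, is $s$-small. This rule takes common prefixes to common prefixes of the same length. So it defines a uniformly Lipschitz map $h_{s,i}$ of $\partial\Delta$. By \eqref{small}, a ray to $x$ keeps its first $n$ labels if $\frac12C_0e^{-\epsilon n}>s(x)$. For large $C_0$ this gives $d(x,h_{s,i}(x))\le s(x)$.

Finally let $i\neq j$, and let $c$ be a nontrivial common prefix of the relabeled rays representing $h_{s,i}(x)$ and $h_{t,j}(y)$. Choose $M$ as in Lemma \ref{walls} (2). The rule cannot have applied to $M$ on both rays. Therefore
\[
\min\{s(x),t(y)\}<C_0e^{-\epsilon|M|}\le Ce^{-\epsilon|c|}.
\]
This is the required lower bound on the distance. If there is no nontrivial common prefix, the distance is at least $1/C$ and the bound is clear.
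\end{proof}

\section{Charts and their subdivisions}\label{charts}
In this section $Z$ is a uniformly branching curve. All constants may depend on $L$ and $\alpha$, and a constant is \emph{absolute} if it depends on nothing else.

\subsection{Charts and collapses}
\begin{definition}
Let $s$ be a gauge and $A$ a graph. An \emph{$s$-chart over $A$ of width at most $D$} is a cover $(U_v)_{v\in A}$ of $Z$ by nonempty sets such that:
\begin{enumerate}
\item each $U_v$ has $s$-width at most $D$;
\item if $v,w$ are adjacent, then $U_v\cap U_w\neq\emptyset$;
\item if $v,w$ are not close, then $U_v$ and $U_w$ are $s$-separated.
\end{enumerate}
It is \emph{reduced} if no $s$-ball meets $U_v$ for three different $v$.
\end{definition}

A map $p\colon B\to A$ of vertex sets is an \emph{$R$-collapse} if it preserves closeness, every edge of $A$ is the image of an edge, and every fiber spans a nonempty connected graph of diameter at most $R$. Taking unions over fibers \emph{pushes forward} an $s$-chart over $B$ of width at most $D$ to an $s$-chart over $A$ of width at most $(R+1)D$. Reduced charts stay reduced.

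The first lemma is a variable scale version of (Z2). Absorbing small sets into large ones of the same color is a standard device, see \cite{LS05}.

\begin{lem}\label{basic}
There are absolute constants $\lambda,C$ such that for every gauge $s$ there is a reduced $\lambda s$-chart of width at most $C$ whose members $V$ satisfy $\diam V\le\inf_Vs$.
\end{lem}

\begin{proof}
Fix a small constant $\rho$ and put $r_j=\rho^{j+2}$ for $j\ge0$. From the cover given by (Z2) at scale $r_j$, keep the members that meet $\{\rho^{j+1}<s\le\rho^j\}$, and say that they have \emph{level} $j$. They have diameter at most $Lr_j$. Since $s$ is $\frac12$-Lipschitz, a set of level $j$ is at distance at least $\rho^{j+1}$ from every set of level at least $j+2$.

Call a set of level $j+1$ a \emph{satellite} of a set of level $j$ if they have the same color and their distance is less than $r_{j+1}/(10L^2)$. For small $\rho$, a satellite belongs to only one set and has no satellites of its own. Merge each set with its satellites, joining it to each of them by an arc of diameter at most $r_{j+1}/(10L)$. We get a cover by sets of bounded $s$-width and of diameter much smaller than $s$. Distinct sets of one color are $t$-separated for some $t\ll s$, so no $t$-ball meets three sets.

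Let $t'\ll t$. Declare two sets adjacent if some $t'$-ball meets both. For each adjacent pair, use (Z1) to join two of their points in such a ball, and add this arc to one of the two sets. Only these two sets occur near the added arc. So we obtain a reduced $t'$-chart.
\end{proof}

Next we break an arbitrary chart into pieces of bounded width. It is important that the constants below do not depend on $D$.

\begin{lem}\label{reduce}
For each $\eta\in(0,\frac14]$ there are $\lambda\le\eta$ and $C$ with the following property. Let $(U_v)$ be an $s$-chart over $A$ of width at most $D$. Then there are a reduced $\lambda s$-chart $(V_n)$ over a graph $Q$ of width at most $C$, a $CD$-collapse $q\colon Q\to A$, and sets $S_v$ for $v\in A$, such that:
\begin{enumerate}
\item $V_n\subset N_{\eta s}(U_{q(n)})\cap N_{\eta s}(S_{q(n)})$;
\item $S_v$ has $\lambda s$-width at most $CD$, and is $\lambda s$-separated from $V_n$ whenever $q(n)\neq v$.
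\end{enumerate}
\end{lem}

\begin{proof}
Choose $s\gg t_0\gg t_1\gg t_2\gg t_3$. The ratios between the $t_i$ are absolute, and $t_0/s$ will be chosen last. Identify the vertices and edges of $A$ with distinct positive integers. Put
\[
S_v=h_{t_0,v}(U_v),\qquad O_v=S_v^{+t_2}.
\]
The sets $O_v$ are pairwise $t_0/C$-separated.

For each edge $e=vw$, pick $x\in U_v\cap U_w$ and use (Z1) to join $h_{t_0,v}(x)$ to $h_{t_0,w}(x)$ by an arc $\gamma$. Prolong $h_{t_1,0}\circ\gamma$ at both ends by arcs from (Z1), to a path $\gamma'$ with the same endpoints as $\gamma$. For $u\ne v,w$, the path $\gamma'$ is $t_1/C$-separated from $S_u$. For its middle part this is (Z3), and the two added arcs lie very near $S_v$ and $S_w$. Now put $\gamma_e=h_{t_2,e}\circ\gamma'$. This path runs from $O_v$ to $O_w$, and it is $t_2/C$-separated from the other sets $O_u$ and from the other paths $\gamma_{e'}$.

Let $(V_n)_{n\in Q}$ be the chart given by Lemma \ref{basic} for the gauge $t_3$, and let $\lambda s$ be its gauge. Call its members \emph{cells}. We define $q$ in three stages.

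First, put $q(n)=v$ if $V_n$ meets $O_v$. The cells that meet one $\lambda s$-arc are pairwise close. So the cells meeting $O_v$ span a connected subgraph, whose diameter is at most the $\lambda s$-width of $O_v$.

Second, let $e=vw$ be an edge. The cells meeting $\gamma_e$ span a connected subgraph of absolutely bounded diameter, on which $q$ so far takes exactly the values $v$ and $w$. Choose a shortest path in this subgraph from a cell with value $v$ to one with value $w$, and give its interior vertices the value $v$. Different edges use different cells.

Third, every point of $Z$ is within $t_0$ of some $S_v$. By (Z1), every cell is within an absolutely bounded distance in $Q$ of the cells treated so far. Take the remaining cells in order of this distance, and give each the value of a neighbor that is nearer.

Every cell $V_n$ is now joined, within its fiber, to a cell meeting $O_{q(n)}$ by a path of absolutely bounded length. Thus the fibers are connected and of diameter at most $CD$. Also $V_n\subset N_{C't_0}(S_{q(n)})$ with $C'$ absolute, so (1) holds once $t_0/s$ is small. Adjacent cells intersect, and hence (1) implies that $q$ preserves closeness. Edges lift by the second stage. Finally, (2) holds because a cell that comes within $t_2$ of $S_v$ meets $O_v$.
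\end{proof}

\subsection{Realization of subdivisions}
\begin{prop}\label{realize}
For all $R,D,\eta>0$ there is $\Phi$ with the following property. Let $(U_v)$ be an $s$-chart over $A$ of width at most $D$, and let $p\colon B\to A$ be an $R$-collapse. Then there is an $(s/\Phi)$-chart $(Y_b)$ over $B$ of width at most $\Phi$ such that $Y_b\subset N_{\eta s}(U_{p(b)})$.
\end{prop}

We call a class of collapses \emph{realizable} if the proposition holds for all its members, with $\Phi$ depending only on the class and on $D$ and $\eta$. We start with one such class.

Let $\mathcal G$ be a countable set. For each $g\in\mathcal G$, choose a vertex $v(g)\in A$ and a nonempty set $E(g)$ of edges at $v(g)$, so that the sets $E(g)$ are pairwise disjoint. Form a graph $A'$ as follows. Add each $g$ as a new vertex adjacent to $v(g)$, and replace each edge $v(g)w\in E(g)$ by an edge $gw$. The collapse $A'\to A$ which sends $g$ to $v(g)$ is called a \emph{splitting}.

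\begin{lem}\label{split}
Splittings are realizable.
\end{lem}

\begin{proof}
Apply Lemma \ref{reduce} and push forward to $A$. This gives a reduced $t$-chart over $A$, with $t\ll s$. Apply the lemma again to this chart, with a very small value of $\eta$, and push forward. After an arbitrarily small displacement, we may therefore assume that there are gauges $t\gg t_0\ge t_1$ and sets $S_v$ such that:
\begin{itemize}
\item $(U_v)$ is a $t_1$-chart of bounded width, and no $(t/2)$-ball meets three of its members;
\item $S_v$ has bounded $t_1$-width, $U_v\subset N_{t_0}(S_v)$, and $S_v$ is $t_1$-separated from $U_u$ for $u\ne v$.
\end{itemize}
In particular $S_v\subset U_v$. Choose $t_1\gg t_2\gg t_3$. Call the edges in $\bigcup E(g)$ \emph{cut}. For a cut edge $e=vw$ put
\[
I_e=\{x\in Z\mid B_{t_2}(x)\text{ meets both }U_v\text{ and }U_w\}.
\]
For $u\in A$ let $U_u^\circ=U_u\setminus\bigcup_eI_e$. For $g\in\mathcal G$ let
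\[
T_g=S_{v(g)}\cup\bigcup_{e\in E(g)}I_e^{+3t_0}.
\]
Each point of $I_e$ is within $3t_0$ of $S_{v(g)}$, so $T_g$ has bounded width. Identify the vertices of $A'$ with distinct natural numbers, and define
\[
Y_u=(U_u^\circ)^{+t_3}\cup h_{t_3,u}(U_u),\qquad
Y_g=\bigcup_{e\in E(g)}I_e^{+t_3}\ \cup\ h_{t_3,g}(T_g).
\]
These sets cover $Z$, and they lie near $U_u$ and $U_{v(g)}$ respectively. They have bounded width, since a point of the first part of either union is joined to the second part by two short arcs.

We check that adjacent sets meet. If $uu'$ is not cut, then a point of $U_u\cap U_{u'}$ lies in no $I_e$, because no $(t/2)$-ball meets three members. So it lies in $Y_u\cap Y_{u'}$. If $e=vw\in E(g)$ and $x\in U_v\cap U_w$, then $h_{t_3,v}(x)$ and $h_{t_3,w}(x)$ lie in $I_e^{+t_3}$. So $Y_g$ meets both $Y_v$ and $Y_w$.

It remains to show that all other pairs are $t_3/C$-separated. Note that $Y_u\subset N_{Lt_3}(U_u)$ and $Y_g\subset N_{Lt_3}(T_g)$.

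\emph{Case 1: $u,u'$ are not close in $A$.} The separation is inherited from $(U_v)$.

\emph{Case 2: $vw$ is cut.} The $t_2$-balls centered in $U_v^\circ$ miss $U_w$, and those centered in $U^\circ_w$ miss $U_v$. The images of $h_{t_3,v}$ and $h_{t_3,w}$ are separated by (Z3).

\emph{Case 3: $g\in\mathcal G$ is not adjacent to $u\in A$.} Then $u\neq v(g)$, so $S_{v(g)}$ is $t_1$-separated from $U_u$. For $e\in E(g)$, the vertex $u$ is not an endpoint of $e$. So $I_e^{+3t_0}$ is $t/C$-separated from $U_u$.

\emph{Case 4: $g\ne g'$ in $\mathcal G$.} The images of $h_{t_3,g}$ and $h_{t_3,g'}$ are separated by (Z3). By symmetry, it suffices to separate $I_e$ from $T_{g'}$ for $e\in E(g)$. If $e'\in E(g')$, then $e$ and $e'$ have at least three endpoints in total, so $I_e$ is $t/C$-separated from $I_{e'}^{+3t_0}$. One endpoint of $e$ differs from $v(g')$, so $I_e$ is $t_1/C$-separated from $S_{v(g')}$.
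\end{proof}

\begin{proof}[Proof of Proposition \ref{realize}]
Compositions of two realizable classes are realizable. Also, if a composition $B^+\to B\to A$ is realized and $B^+\to B$ is a collapse with bounded fibers, then pushing forward realizes $B\to A$.

In each fiber of $p$ choose a rooted spanning tree of depth at most $R$, and contract the trees one level at a time. This reduces us to the case where each fiber $p^{-1}(v)$ has a vertex $c_v$ adjacent to all its other vertices.

Let $A_1$ be the graph on $A\times\N$ in which $(v,i)$ and $(w,j)$ are close exactly when $v$ and $w$ are. The projection $A_1\to A$ is realized by repeating each set. Subdivide every edge of $A_1$ once near each of its ends. This is a composition of two splittings in which all $E(g)$ are single edges. Then, for each $v$, contract all the subdivided edges from $(v,0)$ to the vertices $(v,i)$ into one vertex, again called $v$. We obtain a realizable collapse $A_2\to A$. The graph $A_2$ consists of the vertices of $A$ together with infinitely many internally disjoint paths $v,x,y,w$ for each close pair $v,w$. Here $x$ lies over $v$ and $y$ lies over $w$.

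To each such path assign close vertices $b(x)\in p^{-1}(v)$ and $b(y)\in p^{-1}(w)$. Do this so that every edge of $B$ occurs. For $b\in p^{-1}(v)\setminus\{c_v\}$, let $E(b)$ be the set of edges $vx$ of $A_2$ with $b(x)=b$. It is nonempty, because the edge $bc_v$ occurs. Let $A_3\to A_2$ be the corresponding splitting. Define $A_3\to B$ by
\[
v\mapsto c_v,\qquad b\mapsto b,\qquad x\mapsto b(x).
\]
This map preserves closeness and is onto on edges, and its fibers are stars. So it is a $2$-collapse. Since $A_3\to A$ is realized, so is $p$.
\end{proof}

\section{From charts to quasisymmetries}\label{limit}
\subsection{Control of widths}
The next two propositions are the two halves of one step of the back and forth.

\begin{prop}\label{cut}
There are absolute constants $\lambda\le\frac14$ and $C_1$ with the following property. Given an $s$-chart $(U_v)$ over $A$ of width at most $D$ and an integer $m\ge1$, there are a $2m$-collapse $p\colon B\to A$ and a $\lambda s$-chart $(Y_b)$ over $B$ of width at most $C_1(D/m+1)$ such that $Y_b\subset N_{s/4}(U_{p(b)})$.
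\end{prop}

\begin{proof}
Apply Lemma \ref{reduce} with $\eta=\frac14$. Each fiber of $q$ has a rooted spanning tree of depth at most $CD$. Put $k=\lfloor CD/m\rfloor+1$, and remove from these trees the edges between depths $jk-1$ and $jk$, for all $j\ge1$. Let $B$ be obtained from $Q$ by contracting the remaining subtrees. Then $Q\to B$ is a $2k$-collapse and $B\to A$ is a $2m$-collapse. Push $(V_n)$ forward to $B$.
\end{proof}

\begin{prop}\label{key}
There is an absolute constant $C_1$, and for each $R$ there is a constant $\Phi$, with the following property. Let $(U_v)$ be an $s$-chart over $A$ of width at most $D$, and let $p\colon B\to A$ be an $R$-collapse. Then there are a gauge $\bar s$ with $s/\Phi\le\bar s\le s/4$ and an $\bar s$-chart $(Y_b)$ over $B$ of width at most $C_1D+\Phi$ such that $Y_b\subset N_{s/4}(U_{p(b)})$.
\end{prop}

\begin{proof}
\emph{Step 1: the tubes.} Apply Lemma \ref{reduce} with $\eta=1/100$ to get $(V_n)_{n\in Q}$ and $q\colon Q\to A$. Enlarge $Q$ to a graph $Q'$ as follows. For each pair $n,b$ with $q(n)=p(b)$, attach a path
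\[
n,\quad(n,b,1),\quad(n,b,2).
\]
Also join $(n,b,2)$ to $(n',b,2)$ whenever $nn'$ is an edge of $Q$. The projection $Q'\to Q$ is a $4$-collapse, whatever $R$ is. Proposition \ref{realize}, with $\eta=1/100$, gives a $t$-chart $(W_x)$ over $Q'$ for which both $t/s$ and the bound on the width are absolute constants. The \emph{tube} of $b\in B$ is
\[
T_b=\bigcup_{q(n)=p(b)}W_{(n,b,2)}.
\]
Its $t$-width is at most $CD$, with $C$ absolute. It is $t$-separated from $W_x$ unless $x$ has the form $(n,b,1)$ or $(n,b,2)$.

\emph{Step 2: the thin layers.} Form $Q''$ from $Q'$ by replacing each $n\in Q$ with vertices $(n,b,0)$, where $p(b)=q(n)$. Let $(n,b,0)$ and $(n',b',0)$ be close exactly when $n,n'$ are close and $b,b'$ are close. Join $(n,b,0)$ to $(n,b,1)$. Then $Q''\to Q'$ is an $R$-collapse. Proposition \ref{realize}, with $\eta=1/(10L)$, gives a $t'$-chart $(X_x)$ over $Q''$ of width at most $\Phi_1$, where $t'=t/\Phi_1$ and $\Phi_1\ge1$ depends only on $R$. Put
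\[
Y_b=\bigcup_{n,i}X_{(n,b,i)}.
\]
The three displacements are small, so $Y_b\subset N_{s/4}(U_{p(b)})$. The map $(n,b,i)\mapsto b$ preserves closeness. It is onto on edges, because $q$ is. So $(Y_b)$ is a cover which satisfies conditions (2) and (3) of a $t'$-chart over $B$. Moreover, by the last sentence of Step 1,
\begin{equation}\label{fat}
N_{t/2}(T_b)\text{ meets no $Y_{b'}$ with $b'\ne b$, and hence is contained in }Y_b.
\end{equation}

\emph{Step 3: the new gauge.} Let $T=\bigcup_bT_b$, and define
\[
\bar s(y)=\max\Bigl\{t'(y),\ \sup_{z\in T}\bigl(\tfrac18t(z)-\tfrac12d(y,z)\bigr)\Bigr\}.
\]
This is a gauge with $t'\le\bar s\le t\le s/4$, and $\bar s\ge t/8$ on $T$. If $\bar s(y)>t'(y)$, then some $z\in T$ satisfies $\frac18t(z)-\frac12d(y,z)>\frac12\bar s(y)$. In this case $B_{\bar s}(y)\subset B_{t/2}(z)$, and this ball meets only one $Y_b$ by \eqref{fat}. Thus condition (3) holds for $\bar s$.

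To bound the width, let $y\in X_{(n,b,i)}$. Inside $Y_b$, at most $3\Phi_1$ $t'$-arcs join $y$ to a point of $X_{(n,b,2)}$. That point is within $t(z)/(10L)$ of some $z\in T_b$. By (Z1) and \eqref{fat}, it is joined to $z$ inside $Y_b$ by a number of $t'$-arcs that depends only on $R$. All these arcs are $\bar s$-arcs. Finally, $T_b\subset Y_b$ has $\bar s$-width at most $C_1D$ with $C_1$ absolute, since $\bar s\ge t/8$ on $T_b$.
\end{proof}

\subsection{Passing to the limit}
Theorem \ref{unif} is the case of the next result in which $A_0$ is a single vertex and both gauges equal $1$.

\begin{thm}\label{unif2}
Let $Z$ and $Z'$ be uniformly branching curves. Suppose they have charts $(U^0_v)$ and $(U'^0_v)$ of finite width, with constant gauges, over the same graph $A_0$. Then there is a power quasisymmetry $f\colon Z\to Z'$ such that $d(v,w)\le3$ in $A_0$ whenever $x\in U^0_v$ and $f(x)\in U'^0_w$.
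\end{thm}

\begin{proof}
We may use the same $L$ and $\alpha$ for both spaces, and the same $C_1$ in Propositions \ref{cut} and \ref{key}. Fix an integer $m\ge2C_1^2$, and let $\Phi$ correspond to $R=2m$.

Suppose $Z$ and $Z'$ have charts over one graph, of widths at most $D$ and $D'$. Apply Proposition \ref{cut} to $Z'$, and apply Proposition \ref{key} to $Z$ with the resulting collapse. We get charts over a new common graph, of widths at most $C_1D+\Phi$ and $C_1(D'/m+1)$. Now do the same with the roles of $Z$ and $Z'$ exchanged. The widths become at most
\[
C_1\Bigl(\frac{C_1D+\Phi}m+1\Bigr)\le\frac D2+C
\qquad\text{and}\qquad
C_1^2\Bigl(\frac{D'}m+1\Bigr)+\Phi\le\frac{D'}2+C,
\]
with $C$ independent of $D$ and $D'$. So the widths stay bounded under iteration. We obtain collapses $A_{n+1}\to A_n$, and over each $A_n$ an $s_n$-chart $(U^n_v)$ of $Z$ and an $s'_n$-chart $(U'^n_v)$ of $Z'$, all of width at most some $D_0$. After enlarging $\Phi$,
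\begin{equation}\label{ratio}
s_n/\Phi\le s_{n+1}\le s_n/4,\qquad s'_n/\Phi\le s'_{n+1}\le s'_n/4.
\end{equation}
Let $p_{kn}\colon A_k\to A_n$ be the composite map. Downward induction on $n$, using $\frac14+\frac12\cdot\frac14\cdot\frac98<\frac12$, gives
\begin{equation}\label{nest}
U^k_v\subset N_{s_n/2}(U^n_{p_{kn}(v)}),\qquad U'^k_v\subset N_{s'_n/2}(U'^n_{p_{kn}(v)}).
\end{equation}

For $x\in Z$, choose $v_k\in A_k$ with $x\in U^k_{v_k}$, and choose $x'_k\in U'^k_{v_k}$. By \eqref{nest}, the vertex $p_{kn}(v_k)$ is close to $v_n$ for all $k\ge n$. The sets $U'^n_v$ have diameter at most $D_04^{-n}$, so $(x'_k)$ is a Cauchy sequence. Let $f(x)$ be its limit. For fixed $n$ and large $k$, \eqref{nest} gives $f(x)\in N_{s'_n}(U'^n_{p_{kn}(v_k)})$. Consequently
\begin{equation}\label{match}
x\in U^n_v\text{ and }f(x)\in U'^n_w\quad\Longrightarrow\quad d(v,w)\le3.
\end{equation}
Define $f'\colon Z'\to Z$ in the same way. For every $n$, the points $x$ and $f'f(x)$ lie in sets whose indices are at distance at most $6$ in $A_n$. So $f'f$ is the identity, and likewise $ff'$.

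If $d(x,y)\le s_n(x)$, then by \eqref{match} the points $f(x)$ and $f(y)$ are joined by at most $8D_0$ $s'_n$-arcs. Along each arc the gauge changes by a factor of at most $3/2$. Hence
\[
d(x,y)\le s_n(x)\quad\Longrightarrow\quad d(fx,fy)\le Cs'_n(fx),
\]
and the corresponding implication holds for $f'$. Given $x\neq y$, let $n$ be least with $d(x,y)>s_{n+1}(x)$. The two implications and \eqref{ratio} show that
\[
d(x,y)\asymp s_n(x)\qquad\text{and}\qquad d(fx,fy)\asymp s'_n(fx).
\]
For $n\ge k$, both $s_n(x)/s_k(x)$ and $s'_n(fx)/s'_k(fx)$ lie between $\Phi^{k-n}$ and $4^{k-n}$. It follows that $f$ is a power quasisymmetry.
\end{proof}

\section{Classification of the buildings}\label{buildings}
\subsection{The case of connected boundary}
\begin{proof}[Proof of Theorem \ref{main}]
The boundary of $W(C_5)$ is a circle. So the condition is sufficient by Proposition \ref{isCurve}, Theorem \ref{unif} and Theorem \ref{BS}.

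Conversely, suppose $\Delta(\Gamma)$ is quasi-isometric to $\Delta(C_5)$. Then $W(\Gamma)$ is infinite, and it is hyperbolic because it embeds isometrically in $\Delta(\Gamma)$. Its boundary is homeomorphic to a compact retract of $\partial\Delta(C_5)$. So it is connected by (Z1), and of dimension at most one by (Z2). Since it has more than one point, its dimension is exactly one.
\end{proof}

An atomic graph has no separating clique. Indeed, suppose a vertex $u$ or an edge $uv$ separated it. As there are no leaves and no triangles, every complementary component would contain a vertex outside the star of $u$, and this star would separate. So Theorem \ref{main} applies to atomic graphs.

\begin{proof}[Proof of Theorem \ref{nonrigid}]
Let $Z=\partial\Delta(\Gamma)$ and $\Theta=\diam Z$, and let $\delta>0$ be small. Lemma \ref{basic} gives charts with constant gauges: a chart $(V_n)$ over a graph $Q$ whose members have diameter at most $\delta$, and a chart over a graph $A$ whose members have diameter at most $\Theta/10$. Both graphs have finite diameter by (Z1).

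Let $B$ be the graph on $A\times Q$ in which two vertices are close when both coordinates are. Both projections are collapses. Realize $B\to A$ by Proposition \ref{realize}, with displacement at most $\Theta/10$, and push forward to $Q$. We get a chart $(U_n)$ over $Q$ each of whose members comes within $\Theta/5$ of every point of $Z$. By Theorem \ref{unif2}, there is a power quasisymmetry $f$ of $Z$ with $f(U_n)\subset N_{3\delta}(V_n)$ for all $n$.

Choose $n,n'$ with $d(V_n,V_{n'})\ge\Theta/2$. Choose $x,y\in U_n$ and $x',y'\in U_{n'}$ with $d(x,y),d(x',y')\ge\Theta/2$. Then
\[
\frac{d(x,y)\,d(x',y')}{d(x,x')\,d(y,y')}\ge\frac14,
\]
while the same cross-ratio of the images is at most $C\delta^2$. The boundary map of an isometry changes cross-ratios by a uniformly bounded factor. So for small $\delta$, the quasi-isometry inducing $f$ is not at bounded distance from an isometry.
\end{proof}

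\begin{proof}[Proof of Corollary \ref{polish}]
Let $K$ be the stabilizer of $1$ in $\isom(\Delta)$. Permuting the labels at each wall independently gives elements of $K$. Hence, for every $k$, the group $K$ has finitely many orbits on $k$-tuples of vertices in any ball about $1$. It follows that $K$ is Roelcke precompact, and therefore coarsely bounded. It also follows that the isometries moving $1$ by at most a given amount form finitely many double cosets of $K$. So the vertex-transitive action on $\Delta$ is coarsely proper. By the Milnor--Schwarz lemma of \cite{Ros22}, $\isom(\Delta)$ is quasi-isometric to $\Delta$. Now apply Theorem \ref{main}. The last assertion uses the identification in \cite[Section 4.3]{Hua17}.
\end{proof}

\subsection{Separating cliques}
The remaining argument is a version, for infinite valence, of that of Papasoglu and Whyte \cite{PW02}.

\begin{proof}[Proof of Theorem \ref{four}]
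The boundaries of the four spaces are, in order: empty; nonempty and totally disconnected; nontrivial and connected; disconnected with a nontrivial component. So no two are quasi-isometric. Case (1) is clear, and case (3) is Theorem \ref{main}.

Suppose $\Gamma$ has a separating clique. Splitting repeatedly, write $G(\Gamma)$ as a finite tree of groups. The vertex groups are $G(\Gamma_i)$, where $\Gamma_i$ is a full subgraph with no separating clique. Each edge group is generated by a clique properly contained in both adjacent subgraphs. In the Bass--Serre tree, each vertex has infinitely many edges of each incident type.

Build a graph $Y$ with one copy of $\Delta(\Gamma_i)$ for each coset of $G(\Gamma_i)$. For each coset of an edge group, choose one of its elements and join the two copies of that element by an edge. Edge groups are bounded in the syllable metric, so $Y$ is quasi-isometric to $\Delta(\Gamma)$. Every point of a vertex space is uniformly near the attaching points of infinitely many edges.

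If $\Gamma$ is chordal, then all $\Gamma_i$ are complete, and $Y$ is quasi-isometric to the Bass--Serre tree. This is case (2).

Otherwise some $\Gamma_i$, say $\Gamma_1$, is not complete. Contract each bounded vertex space together with one incident edge whose type points towards $\Gamma_1$. The contracted sets are uniformly bounded. The result is a tree of spaces whose vertex spaces are uniformly quasi-isometric to $\Delta(C_5)$, by Theorem \ref{main}. Every point is still uniformly near infinitely many attaching points.

Replace each vertex space by $\Delta(C_5)$. Then move the attaching points a bounded distance so that every vertex receives infinitely many edges. This can be done by running through the countably many vertices, each infinitely often, and choosing an unused nearby edge every time. These operations are quasi-isometries. The resulting graph does not depend on $\Gamma$, up to isomorphism. Since $C_5\sqcup C_5$ is one of the graphs under consideration, case (4) follows.
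\end{proof}

\end{document}
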